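\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\newcommand{\R}{{\mathbb R}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\bs}{{\mathbf s}}
\newcommand{\bt}{{\mathbf t}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\inn}{{\rm in}}
\newcommand{\out}{{\rm out}}
\newcommand{\equal}{\stackrel{\rm def}{=}}
\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\de{\delta}
\def\la{\lambda}\def\La{\Lambda}\def\Om{\Omega}\def\si{\sigma}
\def\ep{\epsilon}\def\om{\omega}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}[theorem]{Main Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
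\title[Difference Toda scattering and modular functors]
{Difference Toda scattering and the\\ modular functor conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Hilbert space form of the Fock--Goncharov modular
functor conjecture for every split simple group and every
$\hbar>0$. The space attached to a marked surface is the direct
integral, over the Weyl chamber, of the spaces attached to the
surface cut along a loop, equivariantly for mapping classes.
(For the once-punctured torus, a null set of central characters
is excluded.) It follows that positive representations of split
real quantum groups are closed under tensor products in all
types, as conjectured by Frenkel and Ip. In type $A$, such
decompositions come from the difference Whittaker transform at
$|q|=1$. We replace it by the wave operator of the Dehn twist
and prove its asymptotic completeness.
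\end{abstract}

\maketitle
{\small\centerline{{\bf MSC} (2020): 17B37, 13F60, 33D80,
47A40, 57K20}}
\tableofcontents

\setcounter{section}{-1}
\section{\sc Introduction}
The subject of this paper is the spectral transform of the
$q$-Toda theory at $|q|=1$, in the generality required by quantum
higher Teichm\"uller theory: any reduced root system and any loop
on a surface.

Our point of departure is the work \cite{CO} of Cherednik and Orr.
They construct the global difference Whittaker function of an
arbitrary root system, for $|q|<1$, as the kernel of a Fourier
transform. The construction is governed by the Gaussian, and the
Toda operators are derived afterwards. The analytic theory (see
also \cite{Sto}) and cluster algebras are among the further
directions they name. Their series diverge on the unit circle.
The Gaussian of the spectral variable, however, survives there as
a unitary operator, a product of quantum dilogarithms
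(cf.\ \cite{DK}). Geometrically it is a Dehn twist.

Two conjectures depend on diagonalizing such operators. Fock and
Goncharov \cite{FG1,FG2} and, for all groups, Goncharov and Shen
\cite{GS} attach Hilbert spaces $\cH_S$ to a split group $G$ and a
marked surface $S$, with a projective unitary action of the mapping
class group. Let $S'$ be $S$ cut along a loop. The {\em modular
functor conjecture} predicts an isomorphism
\begin{equation}\label{mfc}
\cH_S\ \simeq\ \int^\oplus_{\cC}\cH_{S';\,\la,\la^*}\,d\la,
\qquad \la^*=-w_0(\la),
\end{equation}
equivariant for the stabilizer of the loop; $\cC$ is the Weyl
chamber. Frenkel and Ip \cite{FI} conjectured that the
{\em positive representations} $\cP_\la$ of $U_q(\mathfrak g_\R)$
are closed under tensor products in the sense of direct integrals.
\smallskip

{\bf The case of $A_n$.}
For $A_1$, the Dehn twist was diagonalized by Kashaev \cite{Kas},
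the tensor products were decomposed by Ponsot and Teschner
\cite{PT}, and the modular functor is due to Teschner \cite{Te}.
The Whittaker functions for $A_n$ at $|q|=1$ were introduced in
\cite{KLS}. Schrader and Shapiro proved the unitarity of the
corresponding transform \cite{SS2}, the Frenkel--Ip conjecture
\cite{SS1}, and the algebraic form of the modular functor
conjecture \cite{SS3}, all in type $A$. See \cite{BK} for the
parallel theory with $t\neq 0$.

The method of \cite{SS1,SS3} is to find cluster coordinates in
which the monodromy along the loop becomes the Lax matrix of the
$q$-Toda chain, and then to use the explicit Whittaker kernel.
To our knowledge, such coordinates are not available in other
types, and both conjectures have remained open there.
\smallskip

{\bf The main results.}
Main Theorem \ref{MAIN} establishes (\ref{mfc}) for all $G$, all
$\hbar>0$ and all essential loops. It holds for every central
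character, except that we obtain only almost every character when
the surface is the once-punctured torus. Theorem \ref{TENSOR} proves
the Frenkel--Ip conjecture for all root systems and all parameters.

No special coordinates and no eigenfunctions are used. We regard the
Dehn twist as one step in the motion of a quantum particle with
internal degrees of freedom, repelled by the walls of a Weyl
chamber. The isomorphism (\ref{mfc}) is its wave operator. The main
problem is the surjectivity of this operator, which follows from
three facts. The momentum is monotone. It is bounded, because the
Goncharov--Shen potentials are conserved. Finally, the motion in one
chamber can be compared with the free motion of $W$-antisymmetric
functions, which removes all threshold effects on the walls.

Some of these ideas are borrowed. The classical dynamics is the
factorization dynamics of \cite{HKKR}. Coordinates obtained by
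spinning a triangulation around a loop appear in \cite{FG1,BD}, and
as limits of infinitely many flips in \cite{GMN}. The use of smooth
perturbations and positive commutators for repulsive systems goes
back to Kato and Lavine \cite{Kat,La}. What we need from the cluster
theory is stated in Theorem \ref{KNOWN} and Section \ref{sec:tensor}.
\smallskip

{\bf Perspectives.}
The following questions are not settled here.

a) {\em Schwartz spaces.} The conjectures of \cite{FG2,GS} have
versions for the algebras of regular functions and their Schwartz
spaces. These require the continuation of our transform to complex
$\la$. Its kernel should be a vector-valued Whittaker function,
possibly with a spinor refinement in the sense of \cite{CO}.

b) {\em Other parameters.} The regime $|\hbar|=1$ is not covered,
and neither is the exceptional null set for the once-punctured torus.

\section{\sc Quantized moduli spaces}
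Let $R\subset V=\R^n$ be a reduced irreducible root system with
simple roots $\al_i$, Weyl group $W$ and open dominant chamber $\cC$.
We set $\nu_i=(\al_i,\al_i)/2$, $\al_i^\vee=\al_i/\nu_i$ and
$\mu^*=-w_0(\mu)$. As usual, $(\rho,\al_i^\vee)=1$ and
$(\om_i^\vee,\al_j)=\de_{ij}$. Let $G$ be the split real adjoint
group with Cartan subalgebra $V$, Borel subgroups
$B_\pm\supset N_\pm$ and simple root subgroups $e_i(t),f_i(t)$.
The standard lift of $w_0$ satisfies $\bar w_0^2=1$ and
$\bar w_0e_i(t)\bar w_0=f_{i^*}(-t)$. We fix $\hbar>0$ and write
$\imath=\sqrt{-1}$. The letters $C,c$ denote positive constants.

\subsection{\bf Weyl relations}
Let $\La$ be a finite-dimensional real space with a skew form
$\{\,,\}$. A {\em representation} of $\La$ is a family of
self-adjoint operators $\hat v=\pi(v)$, $v\in\La$, in a separable
Hilbert space, satisfying the Weyl form of the relations
$[\hat u,\hat v]=2\pi\imath\hbar\{u,v\}$. The irreducible ones are
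labeled by {\em central characters}, linear forms on the radical of
$\La$. The regular representation is a multiple of their direct
integral.

A vector is {\em smooth} if all products of the $\hat v$ are defined
on it, and {\em entire} if all $e^{\hat v}$ are. Entire vectors are
smooth and dense. We write $\av{A}_\psi=(\psi,A\psi)$; for positive
$A$ this means $\|A^{1/2}\psi\|^2\in[0,\infty]$. An element
$p\in V\otimes\La$ has the {\em components} $(\mu,p)\in\La$, and
$p^\perp\subset\La$ is their centralizer.

For a {\em multiplier} $\nu>0$, the quantum logarithm and Faddeev's
quantum dilogarithm are
$$
\phi_\nu(t)=\int_\R\frac{\log(1+e^{t+\hbar\nu s})}{4\cosh^2(s/2)}\,ds,
\qquad
\Psi_\nu(t)=\exp\Bigl(\frac{\imath}{2\pi\hbar\nu}
\int_{-\infty}^t\phi_\nu\Bigr).
$$
We often omit $\nu$. For a sufficiently small $0<\de<1/2$,
\begin{equation}\label{phiest}
\begin{gathered}
\phi(t)\ge\log(1+e^t),\qquad \phi(t+s)\le e^{|s|}\phi(t),\\
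|\Psi(t)-1|\le C\min(1,e^{\de t})\,\phi(t)^{1/2}.
\end{gathered}
\end{equation}
The first inequality is Jensen's, and the second is inherited from
$\log(1+e^t)$. Next, $\phi$ is increasing and log-concave (a
convolution of log-concave functions), so $\phi'/\phi\ge c$ for
$t\le0$. Hence $|\Psi-1|\le C\min(1,\phi)$, and the third inequality
follows from $\phi(t)\le Ce^{2\de t}$.

The unitary operator $\Psi(\hat\ell)$, $\ell\in\La$, preserves smooth
vectors, and
\begin{equation}\label{conj}
\Psi_\nu(\hat\ell)^{-1}\,\hat v\,\Psi_\nu(\hat\ell)=
\hat v-\nu^{-1}\{v,\ell\}\,\phi_\nu(\hat\ell).
\end{equation}
Let $\{u,v\}=\nu$ and $\ell=u-v$, and denote the operator
(\ref{conj}) by $\hat w$. Then
\begin{equation}\label{two}
\av{e^{\hat w}}_\psi=\av{e^{\hat u}}_\psi+\av{e^{\hat v}}_\psi
\quad\hbox{for all }\psi.
\end{equation}
This is the basic property of $\Psi$. When $\hat\ell=t$, the operator
$e^{\hat v/2}$ is the continuation to $t-\imath\pi\hbar\nu$. In the
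strip between the two lines, $\Psi$ is holomorphic of exponential
growth and $1/\Psi$ is bounded, and
$|\Psi(t-\imath\pi\hbar\nu)|^2=1+e^t$.

\subsection{\bf Triangles and polygons}
A {\em framed triangle} is a triple of totally positive elements
$b_1,b_2,b_3\in B_+$ such that
\begin{equation}\label{tri}
b_1\bar w_0\,b_2\bar w_0\,b_3\bar w_0=1.
\end{equation}
It describes three flags at the vertices, with a frame (pinning) on
each side. The element $b_j$ is the transport along an arc that cuts
off the corner $j$ and keeps it on the left. This arc exits through
the side where the arc for $j+1$ enters. In the opposite direction,
the transport is $\bar w_0b_j^{-1}\bar w_0\in B_-$. For such an
oriented arc, let $h\in V$ be the logarithm of the Cartan part of
the transport. Reversal replaces $h$ by $h^*$. The notation $h_j$
assumes that the corner $j$ is on the left.

A {\em chart} of a triangle is a choice of a corner, the {\em apex},
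and of a reduced word $i_1\ldots i_l$ for $w_0$. The letters equal
to $i$ divide the word into intervals, the {\em faces of level $i$}.
The transport around the apex is a product of the letters
$e_{i_k}(1)$ and of factors $\exp(x\om_i^\vee)$, one for each face.
These numbers $x$ are coordinates. The first and last faces give the
{\em frozen} coordinates of the two sides through the apex, and there
are $n$ more on the third side, the {\em base}. The remaining,
{\em interior}, coordinates depend only on the flags.

For a side crossed in a given direction, we write its frozen
coordinates as $(\al_i,x)$. Reversal replaces this vector $x$ by
$x^*$. It depends only on the flags and on the frame of that side.
The coordinates have constant Poisson brackets. Consecutive faces
$x,x'$ of level $i$ satisfy $\{x,x'\}=\nu_i$, and other faces of the
same level commute.

A chart of a polygon is a triangulation with a chart on each
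triangle. The vector of a diagonal is the sum of the vectors of the
two glued sides, and its components are no longer frozen.

Each coordinate has a multiplier, which is $\nu_i$ on level $i$. The
{\em mutation} at a non-frozen coordinate $x$ with multiplier $\nu$
has the linear part $Lx=-x$, $Ly=y+\max(0,\{y,x\}/\nu)\,x$. This is
an isometry from the span of the new coordinates to that of the old
ones. The new operators are
$\Psi_\nu(-\hat x)^{-1}\,\widehat{Lv}\;\Psi_\nu(-\hat x)$.
Classically, one replaces $\phi(t)$ by $\log(1+e^t)$ in (\ref{conj}).
A sequence of mutations thus transforms $\pi$ into
\begin{equation}\label{move}
v\ \mapsto\ K^{-1}\pi(Lv)K,\qquad
K=\Psi(\hat\ell_m)\cdots\Psi(\hat\ell_1).
\end{equation}

We collect the results that will be used; see \cite{GS} for the
geometry and \cite{FG2} for the quantization.

\begin{theorem}\label{KNOWN}
(i) Any two charts of a polygon are related by mutations, and the
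transformation (\ref{move}) depends only on the two charts.

(ii) In any chart of a triangle, $h_j$ is $x_\inn+x_\out$ plus a
linear combination of interior coordinates. One has
$$
\{(\mu,h_j),(\mu',x_\out)\}=\tfrac12(\mu,\mu')=
-\{(\mu,h_j),(\mu',x_\inn)\},
$$
and $h_j$ commutes with all other coordinates.

(iii) Let an arc join opposite sides of a quadrilateral, passing
first a triangle $E$ with its apex on the left and then a triangle
$F$ with its apex on the right. Its transport is a word in the
$e_i(1)$ followed by a word in the $f_i(1)$. Moving all $f$ to the
left gives the chart of the other triangulation with the same two
words. Passing $f_j$ through $e_i$ is trivial for $i\ne j$. For $i=j$
it is the mutation at the face $x$ between them, where $L$ adds $x$
to the two adjacent faces of level $i$ and fixes the remaining faces.

(iv) Suppose that all triangles at a vertex $v$ of a polygon have the
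apex $v$, and write the transport around $v$ as
\begin{equation}\label{lus}
e_{i_1}(e^{a_1})\cdots e_{i_M}(e^{a_M})\,e^{h_v}.
\end{equation}
The {\em potential} $\sum_{i_k=i}e^{a_k}$ does not depend on the chart.
It has a quantum lift, which is a Laurent polynomial in every cluster,
and which equals $e^{\hat y}$ whenever the potential is $e^y$ for a
coordinate $y$. These Laurent polynomials, acting on the entire
vectors of their clusters, are restrictions of one symmetric operator.
\end{theorem}

{\bf Comment.} The operator statements are proved in \cite{FG2} for
the regular representation. They pass to every representation of any
subspace containing the elements involved. Indeed, the regular
representation restricts to a multiple of the regular one, and the
operators $e^{\imath\hat v}$ and $\Psi(\hat\ell)$ depend strongly
continuously on the central character.
\smallskip

By (ii), the sum $h_v$ over the corners at a vertex $v$ commutes with
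the non-frozen coordinates. So it is not changed by mutations,
classical or quantum, or by their linear parts.

\begin{lemma}\label{FLIP}
For the flip from (iii), each $\ell_k$ in (\ref{move}) is
$-(\al_{i(k)},x_d)$ plus a combination of interior coordinates, where
$d$ is the diagonal. Its multiplier is $\nu_{i(k)}$, and every $i$
occurs as some $i(k)$. The map $L$ identifies the interior and base
coordinates of the new triangles $E,F$ with those of the old ones.
It preserves $h_E+h_F$, taken along the arc, and
\begin{equation}\label{slide}
\begin{aligned}
L(x^E_\out)&=x^E_\out+h_F,&\quad L(h_F+x^E_\inn)&=x^E_\inn,\\
L(x^F_\inn)&=h_E+x^F_\inn,&\quad L(x^F_\out+h_E)&=x^F_\out.
\end{aligned}
\end{equation}
\end{lemma}
\begin{proof}
Each step replaces three consecutive faces $y,x,y'$ by
$y+x,-x,y'+x$ and interchanges two letters. For every letter, this
preserves the sum of the faces of its level before it, and the sum of
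those after it. In particular, $-\ell_k$ is the sum of the original
faces between the two letters being interchanged. This gives all
claims except the one on the bases.

It also shows that $L$ is the leading term of the classical flip as
all $(\al_i,x_d)\to+\infty$. Keep the triangle $E$ fixed in this
limit. The new $E$ has the same base with the same frame, and its
apex flag tends to the old one, since $e^{x_d}$ contracts $N_-$.
So its base coordinates tend to the old ones. The case of $F$ is
symmetric.
\end{proof}

\begin{lemma}\label{POT}
In the setting of (iv), the quantity
$\sum_{i_k=i}\av{e^{\hat a_k}}_\psi$ does not depend on the chart,
for any $\psi$. It is finite if $\psi$ is entire for some chart of
the polygon. The same holds with $a_k+\eta$ in place of $a_k$, for
any fixed element $\eta$ of an ambient space that commutes with the
non-frozen coordinates.
\end{lemma}
\begin{proof}
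The $a_k$ with $i_k=i$ are the partial sums $\si_1,\ldots,\si_s$ of
the faces of level $i$. By (\ref{two}), the mutation at
$\si_s-\si_{s-1}$ merges the last two terms of the sum, and it leaves
the others unchanged. Continuing, we arrive at $\av{e^{\hat y}}_\psi$,
where $e^y$ is the potential. Since $e^{\hat y}$ is essentially
self-adjoint on entire vectors, (iv) gives the first two claims.
Adding $\eta$ does not change the brackets in the span of the
$\si_j$ and the non-frozen coordinates, so the Comment applies.
\end{proof}

\subsection{\bf Main definition}
A {\em marked surface} $S$ is a compact oriented surface with finitely
many marked points, admitting an ideal triangulation. The interior
marked points are the {\em punctures}. A {\em chart} $\bs$ is an ideal
triangulation, up to isotopy, with a chart on each triangle;
self-folded triangles are allowed. In the orthogonal sum of the
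coordinate spaces of the triangles, let $\La_\bs$ be the span of the
interior coordinates and of the components of the edge vectors,
formed as for polygons.

A {\em move} is a change of chart inside one triangle or one
quadrilateral. It defines a transformation (\ref{move}), where $L$ is
extended by the identity on the other triangles.

\begin{definition}
A representation of $S$ is a family of representations $\pi_\bs$ of
the spaces $\La_\bs$ in one Hilbert space $\cH$, related by
(\ref{move}) for every move. A unitary operator $U$ implements a
mapping class $g$ if $\pi_{g\bs}=U^{-1}\pi_\bs U$ under the natural
identification $\La_{g\bs}=\La_\bs$.
\end{definition}

Flips connect all triangulations, and their relations are generated
by squares and pentagons \cite{FST}. By Theorem \ref{KNOWN}(i), a
representation of one $\La_\bs$ therefore extends uniquely to $S$, and
it suffices to check the condition on $U$ in one chart. In an
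irreducible representation, $U$ is unique up to a phase. These are
the Hilbert spaces and the projective actions of \cite{FG2,GS}. For a
puncture $o$, the sum $h_o$ over the corners at $o$ is central; it is
the logarithm of the monodromy.

\section{\sc Scattering of Toda type}
In this section we fix a representation of an arbitrary $\La$ in $\cH$
and omit the hats. Let $p\in V\otimes\La$ have commuting components.
The {\em Gaussian} is
\begin{equation}\label{gauss}
\cG\equal\exp\Bigl(\frac{\imath\,(p,p)}{4\pi\hbar}\Bigr),\qquad
\cG^{-1}v\,\cG=v+\tfrac12\{(p,p),v\}.
\end{equation}
Let $\cH^+$ be the spectral subspace where $p\in\cC$. A vector is
{\em good} if it is smooth and its spectral support with respect to
$p$ is a compact subset of $\cC$. Good vectors are dense in $\cH^+$.

\subsection{\bf Free motion}
\begin{lemma}\label{FREE}
Let $\{(\mu,p),\ell\}=-(\mu,\be)$ for all $\mu$, where $\be$ is a
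nonempty sum of simple roots, and let $\xi$ be good. Then, for some
$c>0$, the norms of $1_{\ell>-cr}\,\cG^r\xi$ and
$(\Psi(\ell)-1)\cG^r\xi$ are $O(r^{-2})$ as $r\to+\infty$.
\end{lemma}
\begin{proof}
The operators $\ell$ and $k=(\be,p)$ form a canonical pair. Up to a
factor commuting with both, $\cG=e^{\imath\kappa k^2/2}$ for
$\kappa^{-1}=2\pi\hbar(\be,\be)$. Thus $\cG^r\xi$, as a vector-valued
function of $\ell$, is given by
$\int e^{\imath\kappa(k\ell+rk^2/2)}\xi(k)\,dk$. Here $\xi(k)$ is
smooth with compact support in some ray $k>2c$. For $\ell>-cr$,
integration by parts bounds this integral by any negative power of
$|\ell|+r$. Then use (\ref{phiest}).
\end{proof}

Now let $\ell_1,\ldots,\ell_m\in\La$ satisfy
\begin{equation}\label{charge}
\{(\mu,p),\ell_k\}=-(\mu,\al_{i(k)}),\qquad
\{i(1),\ldots,i(m)\}=\{1,\ldots,n\}.
\end{equation}
Take one $\ell_k$ for each index and correct it by components of $p$.
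This gives $x\in V\otimes\La$ with commuting components such that
$\{(\mu,p),(\mu',x)\}=-(\mu,\mu')$. Then $\cH=L^2(V)\otimes\mathcal K$,
where $p=-2\pi\imath\hbar\,\partial_x$, and $W$ acts in the first
factor. We put $x_i=(\al_i,x)$, so $\ell_k-x_{i(k)}\in p^\perp$.

For $\ep>0$, we introduce two cutoffs commuting with $\cG$:
$$
\chi_0=e^{-\ep^2(p,p)},\qquad
\chi=\int_{p^\perp}e^{\imath z}\,g_\ep(z)\,dz,
$$
where $g_\ep$ is a Gaussian probability density of width $\ep$ on
$p^\perp$.

\begin{lemma}\label{CUT}
(i) For any real $a$, one has
$\|e^{ax_{i(k)}}\chi\theta\|\le C\|e^{a\ell_k}\theta\|$.

(ii) If $\eta\in\cH$ is $W$-antisymmetric, then
$\sum_r\|e^{-\de|x_i|}\chi_0\,\cG^r\eta\|^2\le C\|\eta\|^2$.
\end{lemma}
\begin{proof}
(i) Let $z_k=\ell_k-x_{i(k)}$. For real $t$, the Weyl relations give
$$
e^{\imath tx_{i(k)}}\,\chi\,e^{-\imath t\ell_k}=
\int_{p^\perp}e^{\imath z}\,g_\ep(z+tz_k)\,
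e^{\imath(tA(z)+Bt^2)}\,dz
$$
for a linear form $A$ and a constant $B$. The right-hand side is an
entire function of $t$ with values in bounded operators. Put
$t=-\imath a$.

(ii) The operators $\cG$ and $\chi_0$ factor along $\al_i$ and
$\al_i^\perp$. So we may assume that $\eta$ is an odd vector-valued
function of $t=x_i$. In terms of its sine transform,
$$
(\chi_0\cG^r\eta)(t)=\int_0^\infty e^{\imath rck^2}e^{-c'k^2}
\sin(kt)\,\tilde\eta(k)\,dk .
$$
These are the Fourier coefficients of a periodization in the variable
$ck^2$. Apply Parseval's identity, and then the Cauchy--Schwarz
inequality to the sum over the periods, using the factor
$e^{-c'k^2}$. We obtain
$$
\sum_r\|(\chi_0\cG^r\eta)(t)\|^2\le
C\int_0^\infty\frac{\sin^2(kt)}{k}\,\|\tilde\eta(k)\|^2dk
\le C\,|t|\,\|\eta\|^2 .
$$
It remains to integrate against $e^{-2\de|t|}$.
\end{proof}

\subsection{\bf Asymptotic completeness}
We give $\ell_k$ the multiplier $\nu_{i(k)}$ and set
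\begin{equation}\label{dehn}
D\equal\cG\,\Psi(\ell_m)\cdots\Psi(\ell_1).
\end{equation}

\begin{theorem}\label{COMPLETE}
Under (\ref{charge}), the strong limit
$\Om=\lim_{r\to+\infty}D^{-r}\cG^r$ exists on $\cH^+$ and is an
isometry. Its image contains every smooth vector $\psi$ such that
$\sup_{r\ge0}\av{(\rho,p)}_{D^r\psi}<\infty$.
\end{theorem}
\begin{proof}
By Lemma \ref{FREE}, $\sum_r\|(D-\cG)\cG^r\xi\|<\infty$ for good $\xi$.
This gives the first claim. For the second, let $\|\psi\|=1$,
$\psi_r=D^r\psi$ and $\psi_{r,k}=\Psi(\ell_k)\cdots\Psi(\ell_1)\psi_r$.
\smallskip

{\em Monotonicity.} By (\ref{conj}) and (\ref{charge}),
$$
\av{(\rho,p)}_{\psi_{r+1}}-\av{(\rho,p)}_{\psi_r}=
\si_r^2\equal\sum_k\|\phi(\ell_k)^{1/2}\psi_{r,k-1}\|^2 .
$$
Hence $\sum_r\si_r^2<\infty$. Also,
$\|\psi_{r,k}-\psi_r\|\le C\si_r$ by (\ref{phiest}).
\smallskip

{\em The effect of the cutoffs.} Let $z\in p^\perp$, $|z|\le1$. The
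operator $e^{\imath z}$ commutes with $\cG$ and shifts $\ell=\ell_k$
by a constant $s=O(|z|)$. Due to (\ref{phiest}),
$$
|\Psi(t+s)/\Psi(t)-1|\le C|s|\,\phi(t)^{1/2}\phi(t+s)^{1/2}.
$$
Therefore $\Psi(\ell)^{-1}e^{\imath z}\Psi(\ell)-e^{\imath z}=
\phi(\ell)^{1/2}B\,\phi(\ell)^{1/2}$ with $\|B\|\le C|z|$. Summing over
all factors of $D^r$, we get
$|\av{e^{\imath z}}_{\psi_r}-1|\le C|z|$ uniformly in $r$. Both cutoffs
are averages of the operators $e^{\imath z}$, so
\begin{equation}\label{tight}
\sup\nolimits_r\|\chi_0^3\chi\psi_r-\psi_r\|\to0
\quad\hbox{as }\ep\to0 .
\end{equation}

Now fix $\ep$. Split $\psi_{r,k-1}$ according to the sign of $\ell_k$,
and apply Lemma \ref{CUT}(i) with $a=1/2$ to the negative part. Since
$\min(1,e^t)\le C\phi(t)$ and every index occurs in (\ref{charge}),
\begin{equation}\label{away}
\|\min(1,e^{x_i/2})\,\chi\psi_{r,k}\|\le C\si_r
\quad\hbox{for all } i \hbox{ and } 0\le k\le m.
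\end{equation}

{\em Comparison with antisymmetric functions.} Let $\Pi$ be the
projection onto $x\in-\cC$. Put $T_0=\chi_0\Pi\chi_0$, $T=T_0\chi$ and
$\Alt=\sum_{w\in W}{\rm sgn}(w)\,w$. We claim that
$\cG^{-r}\Alt\chi_0T\psi_r$ converges. For an antisymmetric unit
vector $\eta$, let $\eta_r=\chi_0\cG^r\eta$. Then
$(\eta_{r+1},T\psi_{r+1})-(\eta_r,T\psi_r)$ equals
\begin{equation}\label{incr}
\bigl(\eta_r,(\cG^{-1}T_0\cG-T_0)\chi\psi_{r,m}\bigr)+
\sum_k\bigl(\eta_r,T(\Psi(\ell_k)-1)\psi_{r,k-1}\bigr).
\end{equation}

The operators $\chi_0$ and $\chi_0\cG^{\pm1}$ are convolutions with
decaying Gaussians. So the kernel of $\cG^{-1}T_0\cG-T_0$ is
$\int_{-\cC}F(x,y,x')\,dy$, where
$|F|\le Ce^{-c|x-y|^2-c|y-x'|^2}$ and $\int_VF\,dy=0$. We integrate
over $-\cC$ or over its complement, whichever does not contain $x$.
This bounds the kernel by
$$
C\sum\nolimits_i e^{-|x_i|-|x_i'|}\,e^{-c|x-x'|^2}.
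$$
By (\ref{away}), the first term of (\ref{incr}) is at most
$C\si_r\sum_i\|e^{-\de|x_i|}\eta_r\|$.

Next, let $\theta=(\Psi(\ell_k)-1)\psi_{r,k-1}$ and $i=i(k)$. By
(\ref{phiest}), $\|e^{-\de\ell_k}\theta\|\le C\si_r$, so
$\|e^{-\de x_i}\chi\theta\|\le C\si_r$ by Lemma \ref{CUT}(i). The
operator $\chi_0$ is bounded for exponential weights, and $x_i<0$ on
$-\cC$. Hence $\|e^{\de|x_i|}T\theta\|\le C\si_r$, and the other terms
of (\ref{incr}) obey the same bound as the first.

By Lemma \ref{CUT}(ii), the sum of the absolute values of (\ref{incr})
over $r\ge r_0$ is at most $C(\sum_{r\ge r_0}\si_r^2)^{1/2}$,
uniformly in $\eta$. This proves the claim:
$\Alt\chi_0T\psi_r=\cG^r\zeta+o(1)$ for some $\zeta\in\cH$.
\smallskip

{\em Conclusion.} By (\ref{away}), $(1-\Pi)\chi_0^j\chi\psi_r\to0$ for
each $j$. Since $\Pi\Alt\Pi=\Pi$, we obtain
$\chi_0^3\chi\psi_r=\Pi\,\cG^r\zeta+o(1)$. Let $\xi$ be the projection
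of $\zeta$ onto $\cH^+$. Lemma \ref{FREE} for $\ell=x_i$ and the
$W$-symmetry give $\Pi\,\cG^r\zeta=\cG^r\xi+o(1)$. Thus
$$
\|\psi-\Om\xi\|=\lim\nolimits_r\|\psi_r-\cG^r\xi\|\le
\sup\nolimits_r\|\psi_r-\chi_0^3\chi\psi_r\|.
$$
The image of $\Om$ is closed, so it contains $\psi$ by (\ref{tight}).
\end{proof}

\section{\sc Cutting along a loop}
Let $\ga$ be an oriented simple loop on $S$ that does not bound a disc
with at most one puncture. Cutting along $\ga$ and collapsing the two
new circles gives a marked surface $S'$. Its new punctures are $o_+$,
on the right of $\ga$, and $o_-$, on the left.

\subsection{\bf Strands and bands}
Given a chart $\bs$, put $\ga$ in minimal position. It meets the
triangles in {\em strands}, arcs that cut off corners. We define
$$
p\ \equal\ \sum\nolimits_{\rm strands}h\ \in\ V\otimes\La_\bs .
$$
The strands divide each triangle into one {\em central piece} and
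several {\em bands}. Each band runs around a corner, so it has a
vector $h$ once a direction is chosen. The bands form {\em chains}
(possibly empty) joining the sides of central pieces. There are no
closed chains, by the assumption on $\ga$.

Collapsing the chains to edges, we obtain a triangulation of $S'$ with
the same set of triangles. Keeping their charts, we get a chart $\bs'$
with $\dim\La_{\bs'}=\dim\La_\bs$. Let $\iota:\La_{\bs'}\to\La_\bs$ be
the identity on interior and boundary coordinates. For an edge coming
from a chain, put
$$
\iota(x_\out+x_\inn)\ =\ x_\out+\sum\nolimits_{\rm bands}h+x_\inn,
$$
where $x_\out$ and $x_\inn$ belong to the triangles at the two ends of
the chain. This lies in $V\otimes\La_\bs$ by Theorem \ref{KNOWN}(ii).
Every strand has exactly one piece on its right and one on its left,
which gives
\begin{equation}\label{iotah}
\iota(h_{o_+})=p,\qquad \iota(h_{o_-})=p^*.
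\end{equation}

\begin{lemma}\label{ISOM}
The map $\iota$ preserves the brackets. In particular, the components
of $p$ commute, and $\iota(\La_{\bs'})\subset p^\perp$.
\end{lemma}
\begin{proof}
The loop divides the edges of $\bs$ into segments. An element of the
image of $\iota$ is a sum of interior coordinates, terms $(\mu,x)$ at
the sides of central pieces, and terms $(\mu,h)$ at bands. Consider
two terms of the last two kinds in one triangle, at least one of them
a band. By Theorem \ref{KNOWN}(ii), their bracket is a sum over the
sides that they meet in two distinct segments. Such a side contributes
$\pm\frac12(\mu,\mu')$, where both weights refer to the outgoing
direction, and the sign is $+$ if the first segment is to the left of
the second. (For two bands at the same corner, the two contributions
cancel, as they should.)

Each pair of segments of an edge receives opposite contributions from
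its two sides. The bands commute with the interior coordinates. So
only the brackets within central pieces remain, and these are the
brackets of $\La_{\bs'}$. The last claims follow from (\ref{iotah}).
\end{proof}

\subsection{\bf Action of flips}
Inside a quadrilateral, an arc of $\ga$ either cuts off a vertex or
joins opposite sides. Arcs of the second kind will be called
{\em through arcs}; they are parallel to each other. Suppose that
they are present. After changing the charts of the triangles, the
flip or its inverse is the one from Lemma \ref{FLIP} for a through
arc. In the first case we call the flip {\em positive}. This notion
does not depend on the direction of the arc.

\begin{lemma}\label{MOVES}
Let $\bs\to\bt$ be a move.

(i) Suppose that it takes place in a triangle, or is a flip without
through arcs. Then $\bt'$ results from $\bs'$ by the same move,
$\iota$ commutes with its mutations, and $\pi_\bt(p)=\pi_\bs(p)$.

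(ii) For a positive flip, $\bt'=\bs'$ and $L\,\iota_\bt=\iota_\bs$,
and every $\ell_k$ satisfies the assumption of Lemma \ref{FREE}.
\end{lemma}
\begin{proof}
(i) The central pieces fill a copy of the polygon, and $\iota$ is the
identity on its non-frozen coordinates. The bands and strands form
complete fans around its vertices. They enter $\iota$ and $p$ only
through the vectors $h_v$, which the mutations do not affect.

(ii) The region of the quadrilateral adjacent to the base of $E$, once
the fans are removed, consists of the central piece of $E$ and one
band of $F$. This is so both before and after the flip, and the same
holds with $E$ and $F$ interchanged. Hence $\bt'=\bs'$. Relations
(\ref{slide}) match the contributions of these two regions to $\iota$.
The other regions contribute $h_v$ or $h_E+h_F$, which $L$ preserves.

Finally, we compute $\{(\mu,p),(\al_i,x_d)\}$ by Theorem
\ref{KNOWN}(ii). An arc cutting off a vertex contributes zero. A
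through arc contributes $(\mu,\al_i)$ or $(\mu,\al_i^*)$, according to
its direction.
\end{proof}

We call $\ga$ {\em accessible} if every component of
$S\setminus\ga$ contains a marked point. In this case, choose disjoint
paths from the two sides of $\ga$ to marked points. A neighborhood of
$\ga$ and these paths is an annulus with one marked point on each
boundary circle. It consists of two triangles $E,F$, each containing
one strand, which runs around its apex. A chart containing these
triangles will be called {\em annular}.

Exactly one of the two edges crossed by $\ga$ has a positive flip. This
flip sends $\bs$ to $\tau\bs$, where $\tau$ is a Dehn twist along
$\ga$. We take the twists of this handedness for all loops.

Let $\pi$ be a representation of $S$. We denote by $\cG_\bs$ and
$\cH_\bs^+$ the objects of Section 2 for $\pi_\bs(p)$. By Lemma
\ref{ISOM}, $\pi_\bs\circ\iota$ extends to a representation
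$\pi^{[\bs]}$ of $S'$. It commutes with $\pi_\bs(p)$.

\begin{proposition}\label{CHANGE}
(i) The image of $\iota$ is $p^\perp$, and it has codimension $n$.

(ii) For any charts $\bs,\bt$, there is a unitary $J$ such that
$$
J\pi^{[\bs]}J^{-1}=\pi^{[\bt]}\quad\hbox{and}\quad
(J-1)\,\cG_\bs^r\,\xi\to0\ \hbox{ for }\ \xi\in\cH_\bs^+ .
$$
In particular, $J\cG_\bs=\cG_\bt J$ and $J\cH^+_\bs=\cH^+_\bt$.
\end{proposition}
\begin{proof}
(i) By Lemma \ref{MOVES}, one chart is enough. For accessible $\ga$,
take an annular one. Otherwise $\ga$ bounds an unmarked subsurface,
and we take an edge parallel to $\ga$. To triangulate the part enclosed
by this edge, slit one edge of a one-vertex triangulation of the closed
surface of the same genus, and insert a triangle based on our edge.

In both charts, all chains but one cross pairwise disjoint sets of
edges, each edge once. So $\dim\ker\iota\le n$. Also, some edge has
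exactly one through arc, so $p^\perp$ has codimension $n$. Now use
Lemma \ref{ISOM}.

(ii) For the moves from Lemma \ref{MOVES}(i), take $J=1$. For a
positive flip, take $J=K^{-1}$ from (\ref{move}) and apply Lemma
\ref{FREE}. By (\ref{iotah}), the first relation implies the last two.
Hence the required properties pass to products and inverses.
\end{proof}

\subsection{\bf Main theorem}
\begin{maintheorem}\label{MAIN}
Let $\pi$ be an irreducible representation of $S$ in $\cH$. If the
component containing $\ga$ is a once-punctured torus, we assume that
the central character lies outside a certain null set.

(i) The twist $\tau$ is implemented by a unitary $D$ such that, for
every chart $\bs$, the strong limit
$$
\Om_\bs=\lim_{r\to+\infty}D^{-r}\cG_\bs^r:\ \cH^+_\bs\to\cH
$$
exists and is unitary.

(ii) There is a unique representation $\pi'$ of $S'$ in $\cH$ such
that, strongly,
\begin{equation}\label{limit}
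e^{\imath\,\pi'_{\bs'}(v)}=\lim_{r\to+\infty}
e^{\imath\,\pi_{\tau^r\bs}(\iota v)}
\quad\hbox{for all }\bs\hbox{ and }v\in\La_{\bs'}.
\end{equation}
Let $U$ implement in $\pi$ a mapping class preserving $\ga$. Then $U$
implements in $\pi'$ the induced mapping class of $S'$.

(iii) One has $\pi'\simeq\int^\oplus_\cC\pi'_\la\,d\la$ for the
Lebesgue measure. Here $\pi'_\la$ is the irreducible representation
with $h_{o_+}=\la$, $h_{o_-}=\la^*$, and with the other central values
inherited from $\pi$ through $\iota$. The operator $D$ acts on
$\pi'_\la$ by the scalar $\exp\bigl(\imath(\la,\la)/4\pi\hbar\bigr)$.
\end{maintheorem}
\begin{proof}
Claim (i) is proved in the next section. Let us deduce the rest.

Proposition \ref{CHANGE}(ii) gives
$\Om_\bt J=\lim D^{-r}J\cG_\bs^r=\Om_\bs$. This shows that it suffices
to check (i) in one chart. It also shows that
$\pi'\equal\Om_\bs\,\pi^{[\bs]}\,\Om_\bs^{-1}$ does not depend on $\bs$.

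The operator $A=e^{\imath\pi_\bs(\iota v)}$ commutes with $\cG_\bs$.
Therefore, for $\xi\in\cH^+_\bs$,
$$
D^{-r}AD^r\,\Om_\bs\xi=D^{-r}\cG_\bs^rA\xi+o(1)\to\Om_\bs A\xi,
$$
which is (\ref{limit}). A mapping class preserving $\ga$ commutes with
$\tau$. Conjugating (\ref{limit}) by $U$, we obtain (ii).

Write $\cH=L^2(V)\otimes\mathcal K$ as in Section 2, now with $p$ acting
by multiplication. Since $\pi$ is irreducible,
$p^\perp=\iota(\La_{\bs'})$ acts irreducibly in each fiber
$\mathcal K$. The subspace $\cH^+_\bs$ is the integral of the fibers
over $\cC$. Together with (\ref{iotah}) and
$D\Om_\bs=\Om_\bs\cG_\bs$, this gives (iii).
\end{proof}

{\bf Comment.} If the mapping class preserves the orientation of $\ga$,
then $U$ commutes with $h_{o_+}$. So $U$ is the direct integral of
operators implementing this class in the $\pi'_\la$. This is the
equivariance in (\ref{mfc}). By (\ref{limit}), the decomposition does
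not depend on any choices.

\section{\sc Dehn twists}
\subsection{\bf Annular charts}
Let $\ga$ be accessible and $\bs$ annular. Consider the positive flip
$\bs\to\tau\bs$ at the edge $d$. There is exactly one through arc, so
its $\ell_k$ satisfy (\ref{charge}). By Lemma \ref{MOVES}(ii) and
Proposition \ref{CHANGE}(i), the automorphism $L$ of
$\La_{\tau\bs}=\La_\bs$ is the identity on $p^\perp$. By (\ref{slide}),
$$
L(x_d)=L(x^E_\out+x^F_\inn)=x_d+h_E+h_F=x_d+p .
$$
Comparing with (\ref{gauss}), we see that
$\pi_\bs(Lv)=\cG_\bs^{-1}\pi_\bs(v)\,\cG_\bs$. Thus, in any
representation of $S$, the operator $D$ from (\ref{dehn}) implements
$\tau$. To apply Theorem \ref{COMPLETE}, it remains to bound the
momentum.

\subsection{\bf The main estimate}
\begin{lemma}\label{WEIGHT}
In (\ref{tri}), write $b_1$ in the form (\ref{lus}), and let
$\be_k^\vee=s_{i_l}\cdots s_{i_{k+1}}(\al_{i_k}^\vee)$. These are the
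positive coroots, and
$$
\sum\nolimits_k a_k\,\be_k^\vee=h_1+h_3-h_2^*,\qquad
\sum\nolimits_k(\al_{i_k},h)\,\be_k^\vee=h+h^*\ \ (h\in V).
$$
\end{lemma}
\begin{proof}
The second sum telescopes. For the first, use that
$f_j(t)\in N_+\bar s_j\,\al_j^\vee(t)N_+$ up to signs. Multiplying
along the reduced word, we find that $\bar w_0b_1\bar w_0$ lies, up to
signs, in $N_+\bar w_0e^{u}N_+$ for
$u=(\sum_k a_k\be_k^\vee)^*-h_1^*$. On the other hand,
$\bar w_0b_1\bar w_0=b_3^{-1}\bar w_0b_2^{-1}$ gives $u=h_3^*-h_2$.
\end{proof}

\begin{proposition}\label{BOUND}
Let $\bs$ be annular, and suppose that the bases of $E$ and $F$ are not
glued to each other. Then, in any representation of $S$, the sequence
$\av{(\rho,p)}_{D^r\psi}$ is bounded above for every entire vector
$\psi$ of $\pi_\bs$. Consequently, $\Om_\bs$ is unitary.
\end{proposition}
\begin{proof}
Let $v$ be the marked point of the annulus on the base of $E$. Go
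around $v$ inside the annulus, from this base back to itself, keeping
$v$ on the left. We pass three corners: a base corner of $E$, the apex
of $F$, and the other base corner of $E$. Let $h^1,h^2,h^3$ be their
vectors. If the base of $E$ is glued to another triangle, let $h^0$ be
the side vector of that triangle; otherwise $h^0=0$. By assumption,
$h^0$ commutes with the coordinates of $E$ and $F$.

For $j=1,2,3$, choose a chart of the corresponding triangle with the
apex at the $j$-th corner. With $a_k$ from (\ref{lus}) for this corner,
put
$$
a_k^j=a_k+(\al_{i_k},\,h^0+\cdots+h^{j-1}),\qquad
\cE(\bs)\equal\sum\nolimits_{j,k}\av{\,e^{\hat a_k^j}\,}_\psi .
$$
Each $a_k^j$ is a combination of coordinates of the resulting chart of
$S$, so it acts in $\cH$. By Lemma \ref{POT} for triangles, $\cE(\bs)$
is finite and does not depend on the reduced words.

The quadrilateral of the flip has two vertices over $v$, and the three
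corners are divided between them. The flip merges two of the corners
and splits the third. Apply Lemma \ref{POT} to the first vertex $v_1$
with $\eta=(\al_i,h^0)$, and to the second vertex with
$\eta=(\al_i,h^0+h_{v_1})$. We get $\cE(\tau^r\bs)=\cE(\bs)$ for all
$r$. The sum $H=h^0+h^1+h^2+h^3$ is also represented by the same
operators in all charts $\tau^r\bs$.

Now apply Lemma \ref{WEIGHT} to the third corner. In (\ref{tri}), it is
followed by the first corner and then by the apex of $E$. Put
$m_k=(\rho,\be_k^\vee)>0$. Since $\rho^*=\rho$ and
$(\rho,h^2)=(\rho,h_F)$,
$$
\sum\nolimits_km_k\,a_k^3=(\rho,\,h^3+h_E-h^1)+2(\rho,\,h^0+h^1+h^2)
=(\rho,\,H+h^0+p).
$$
The term $h^0$ on the right is needed: the sum $H$ contains the two
sides of the base edge at the beginning of the path, but only one at its
end. Thus $(\rho,H+h^0)\in\La_\bs$, and this is the element of $\La_\bs$
whose operator is common to all charts $\tau^r\bs$.

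Let $\|\psi\|=1$, and use this identity in the chart $\tau^r\bs$. By
Jensen's inequality, $\av{\hat a_k^3}_\psi\le\log\cE(\tau^r\bs)$.
Since $\pi_{\tau^r\bs}(p)=D^{-r}\pi_\bs(p)D^r$, we arrive at
$$
\av{(\rho,p)}_{D^r\psi}\ \le\
\Bigl(\sum\nolimits_km_k\Bigr)\log\cE(\bs)-\av{(\rho,H+h^0)}_\psi .
$$
Entire vectors are dense, so $\Om_\bs$ is surjective by Theorem
\ref{COMPLETE}.
\end{proof}

The bases of $E$ and $F$ are glued to each other only for the
once-punctured torus. In this case, unglue them and apply the
proposition to the regular representation of the annulus. Its
restriction to $\La_\bs$ is a multiple of the regular representation.
The operators $D$, $\cG_\bs$ and $\Om_\bs$ decompose over the central
characters, so $\Om_\bs$ is unitary for almost all of them. This proves
Theorem \ref{MAIN} for accessible loops.

\subsection{\bf Arbitrary loops}
Now let $\ga$ bound an unmarked subsurface, and let $\pi$ be
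irreducible. By the chain relation, $\tau$ is a product of twists along
nonseparating loops, which are accessible. So $\tau$ is implemented by
some unitary $D$.

Choose a nonseparating loop $\ga_1$ in the subsurface and a chart $\bs$
that is annular for $\ga_1$. The objects attached to $\ga_1$ will carry
the index $1$, and we omit the index $\bs$. An arc of $\ga$ inside the
annulus is disjoint from $\ga_1$, so it runs around one of the two
marked points. It is not a through arc. Hence $p$ commutes with the
dilogarithms in $D_1$. It also lies in the image of $\iota_1$: it is the
image of the vector $p$ of $\ga$ on the cut surface $S_1$. So $p$
commutes with $p_1$, $D_1$ and $\Om_1$.

The loop $\ga$ is accessible in $S_1$, and Proposition \ref{BOUND}
applies to the representation of $S_1$ in $\cH_1^+$. It provides a
unitary $D_2$ implementing $\tau$ in $\cH_1^+$ such that
$$
\Om_2=\lim D_2^{-r}\cG^r:\ \cH^+\cap\cH_1^+\to\cH_1^+
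$$
is unitary. By Theorem \ref{MAIN} for $\ga_1$, the operator
$\Om_1^{-1}D\Om_1$ also implements $\tau$, and the fibers over $p_1$ are
irreducible. Therefore $D_2=u_1(p_1)\,\Om_1^{-1}D\Om_1$ for a unimodular
function $u_1$. Put $\tilde D=\Om_1D_2\Om_1^{-1}$. Then
\begin{equation}\label{twoloops}
\lim\tilde D^{-r}\cG^r=\Om_1\Om_2\Om_1^{-1}
\end{equation}
is unitary from $\cH^+$ onto $\cH$. It remains to show that $u_1$ is
constant, since then $\tilde D$ implements $\tau$.

Take $J$ from Proposition \ref{CHANGE} for $\bt=\tau\bs$. Since
$(\tau\bs)'=\bs'$, the operator $DJ$ commutes with $\pi_\bs(p^\perp)$.
By irreducibility, $DJ=u(p)$ for some function $u$. For $\xi\in\cH^+$,
we get
$$
(D-u(p))\,\cG^r\xi=D(1-J)\,\cG^r\xi\to0 .
$$
On the other hand, the convergence in (\ref{twoloops}) implies
$(\tilde D-\cG)\cG^r\xi\to0$. Here
$\tilde D=\Om_1u_1(p_1)\Om_1^{-1}D$, and $\Om_1$ commutes with $p$.
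Comparing the two limits gives $u_1(p_1)\,u(p)=\cG$ on
$\cH^+\cap\cH_1^+$. In every fiber over $p_1$, the spectral measure of
$p$ is equivalent to the Lebesgue measure. Since $\cG$ is a function of
$p$ alone, $u_1$ is constant. This completes the proof of Theorem
\ref{MAIN}.\qed

\section{\sc Positive representations}
\subsection{\bf Tensor products}\label{sec:tensor}
We use the cluster realization of positive representations from
\cite{Ip,GS}. Let $\odot$ be the disc with one puncture $o$ and two
boundary marked points $v_1,v_2$, divided into two triangles by edges
from $o$ to $v_1$ and $v_2$. The radical of its coordinate space is
spanned by the components of $h_o$ and $h_{v_1}+h_{v_2}^*$. The space
$\cP_\la\simeq L^2(\R^{|R_+|})$ is the irreducible representation of
$\odot$ with $h_o=\la$ and $h_{v_1}+h_{v_2}^*=0$.

The rescaled Chevalley generators of $U_q(\mathfrak g_\R)$,
$q=e^{\pi\imath\hbar}$, are the potentials at $v_1$ and $v_2$. They are
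the positive self-adjoint operators given by the quadratic forms of
Lemma \ref{POT}. The Cartan generators are the exponentials of the
components of $h_{v_1}$. The modular dual generators are powers of
these operators.

The coproduct corresponds to gluing two discs along a boundary edge.
Thus $\cP_\la\otimes\cP_\mu$ is an irreducible representation of the
twice-punctured disc with $h_{v_1}+h_{v_2}^*=0$, and the generators act
by the same formulas.

\begin{theorem}\label{TENSOR}
Let $R$ and $\hbar>0$ be arbitrary.

(i) For all $\la,\mu\in V$, there is a unitary equivalence
$$
\cP_\la\otimes\cP_\mu\ \simeq\
\int^\oplus_\cC\cP_\kappa\otimes M_{\la\mu}^\kappa\ d\kappa
$$
intertwining the generators as self-adjoint operators. Here
$M_{\la\mu}^\kappa\simeq L^2(\R^{|R_+|-n})$ is the irreducible
representation of the thrice-punctured sphere with the monodromies
$\la,\mu,\kappa^*$.

(ii) Consider the annulus with two marked points on each boundary
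circle, and an irreducible representation with $h_{v_1}+h_{v_2}^*=0$ on
both circles. For the two copies of the quantum group, it has the
Peter--Weyl decomposition
$\int^\oplus_\cC\cP_\la\otimes\cP_{\la^*}\,d\la$.
\end{theorem}
\begin{proof}
Apply Theorem \ref{MAIN} to the loop around both punctures in (i), and
to the core of the annulus in (ii). In the first case, $S'$ is the
disjoint union of $\odot$ and the thrice-punctured sphere. In the
second, it is two copies of $\odot$. An irreducible representation of a
disjoint union is a tensor product. This gives the decompositions of
the spaces; the number of variables in $M_{\la\mu}^\kappa$ is
$2|R_+|-n-|R_+|$.

We must check that $\pi$ and $\pi'$ have the same potentials and the
same $h_v$ at each boundary marked point $v$. Flips inside the fan of
triangles at $v$ lead to a chart $\bs$ in which $v$ has a single corner,
in a triangle $\Delta$. By Lemma \ref{POT}, the generators at $v$ can be
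computed in this chart, both on $S$ and on $S'$. They involve only the
interior coordinates of $\Delta$ and those of its two boundary sides.

The loop does not meet $\Delta$, so $\iota$ is the identity on these
coordinates. Also, $\tau^r\bs$ is obtained from $\bs$ by moves outside
$\Delta$, which do not change them. Hence the sequence (\ref{limit}) is
constant for them.
\end{proof}

\subsection{\bf Examples}
For $A_1$, an annular chart has two edges crossing the loop, with
coordinates $x$ (the positive edge) and $x'$. Then $(\al,p)=x+x'$ and
$D=\cG\,\Psi(\ell)$ for $\ell=-x$. Up to a conserved factor, the sum
$\cE$ from Proposition \ref{BOUND} is the quadratic form of
$$
e^{(\om,p)}+e^{(\om,p)+\ell}+e^{-(\om,p)},
$$
where $\om$ is the fundamental weight. This is the positive real form
of the $q$-Toda operator $(1-X_\al^{-1})\Gamma_\om+\Gamma_{-\om}$ of
\cite{CO}, and we recover the spectrum of the Dehn twist found in
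\cite{Kas}.

For $A_2$, take the words $121$ for $E$ and $212$ for $F$. Let $y,y'$ be
their interior coordinates and $x_1,x_2$ the coordinates of the positive
edge. Then
$$
D=\cG\,\Psi(-x_2-y')\,\Psi(-x_1-y)\,\Psi(-x_1)\,\Psi(-x_2).
$$
The Gaussian and the last two factors form the time evolution of the
$q$-Toda chain. The other two factors couple it to the internal
variables $y,y'$. In type $A$, this coupling can be removed by further
mutations \cite{SS1}. Theorem \ref{COMPLETE} makes that step
unnecessary, which is why it applies to all root systems.

\begin{thebibliography}{HKKR}

\bibitem[BK]{BK} N.~Belousov, and S.~Khoroshkin,
{\em Ruijsenaars spectral transform}, Preprint arXiv:2411.19659 (2024).

\bibitem[BD]{BD} F.~Bonahon, and G.~Dreyer,
{\em Parameterizing Hitchin components}, Duke Math. J. 163 (2014).

\bibitem[CO]{CO} I.~Cherednik, and D.~Orr,
{\em Nonsymmetric difference Whittaker functions},
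Math. Z. 279 (2015); arXiv:1302.4094.

\bibitem[DK]{DK} P.~Di Francesco, and R.~Kedem,
{\em Macdonald duality and the proof of the quantum $Q$-system
conjecture}, Selecta Math. 30 (2024).

\bibitem[FG1]{FG1} V.~Fock, and A.~Goncharov,
{\em Moduli spaces of local systems and higher Teichm\"uller theory},
Publ. Math. IHES 103 (2006), 1--211.

\bibitem[FG2]{FG2} V.~Fock, and A.~Goncharov,
{\em The quantum dilogarithm and representations of quantum cluster
varieties}, Inventiones Math. 175 (2009), 223--286.

\bibitem[FST]{FST} S.~Fomin, M.~Shapiro, and D.~Thurston,
{\em Cluster algebras and triangulated surfaces, I},
Acta Math. 201 (2008), 83--146.

\bibitem[FI]{FI} I.~Frenkel, and I.~Ip,
{\em Positive representations of split real quantum groups and future
perspectives}, IMRN 8 (2014), 2126--2164.

\bibitem[GMN]{GMN} D.~Gaiotto, G.~Moore, and A.~Neitzke,
{\em Wall-crossing, Hitchin systems, and the WKB approximation},
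Adv. Math. 234 (2013), 239--403.

\bibitem[GS]{GS} A.~Goncharov, and L.~Shen,
{\em Quantum geometry of moduli spaces of local systems and
representation theory}, Preprint arXiv:1904.10491 (2019).

\bibitem[HKKR]{HKKR} T.~Hoffmann, J.~Kellendonk, N.~Kutz, and
N.~Reshetikhin, {\em Factorization dynamics and Coxeter--Toda
lattices}, Commun. Math. Phys. 212 (2000), 297--321.

\bibitem[Ip]{Ip} I.~Ip,
{\em Cluster realization of $\mathcal U_q(\mathfrak g)$ and
factorizations of the universal $R$-matrix}, Selecta Math. 24 (2018).

\bibitem[Kas]{Kas} R.~Kashaev,
{\em On the spectrum of Dehn twists in quantum Teichm\"uller theory},
Physics and Combinatorics 2000, World Scientific (2001).

\bibitem[Kat]{Kat} T.~Kato,
{\em Wave operators and similarity for some non-selfadjoint operators},
Math. Ann. 162 (1966), 258--279.

\bibitem[KLS]{KLS} S.~Kharchev, D.~Lebedev, and M.~Semenov-Tian-Shansky,
{\em Unitary representations of $U_q(\mathfrak{sl}(2,\R))$, the modular
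double and the multiparticle $q$-deformed Toda chain},
Commun. Math. Phys. 225 (2002), 573--609.

\bibitem[La]{La} R.~Lavine,
{\em Completeness of the wave operators in the repulsive $N$-body
problem}, J. Math. Phys. 14 (1973).

\bibitem[PT]{PT} B.~Ponsot, and J.~Teschner,
{\em Clebsch--Gordan and Racah--Wigner coefficients for a continuous
series of representations of $U_q(\mathfrak{sl}(2,\R))$},
Commun. Math. Phys. 224 (2001), 613--655.

\bibitem[SS1]{SS1} G.~Schrader, and A.~Shapiro,
{\em Continuous tensor categories from quantum groups I: algebraic
aspects}, Preprint arXiv:1708.08107 (2017).

\bibitem[SS2]{SS2} G.~Schrader, and A.~Shapiro,
{\em On $b$-Whittaker functions}, Preprint arXiv:1806.00747 (2018).

\bibitem[SS3]{SS3} G.~Schrader, and A.~Shapiro,
{\em The algebraic modular functor conjecture for quantum
Teichm\"uller theory}, Preprint (2025).

\bibitem[Sto]{Sto} J.~Stokman,
{\em The $c$-function expansion of a basic hypergeometric function
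associated to root systems}, Annals of Math. 179 (2014);
arXiv:1109.0613.

\bibitem[Te]{Te} J.~Teschner,
{\em An analog of a modular functor from quantized Teichm\"uller
theory}, Handbook of Teichm\"uller theory, Vol.~I, EMS (2007).

\end{thebibliography}
\end{document}
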